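\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{metathm}{Theorem}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\hol}{\mathrm{hol}}

\begin{document}

\title{Rank rigidity for systolic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a systolic group is virtually cyclic, is acylindrically hyperbolic, or acts geometrically on a building of type $(2,3,6)$. Since Przytycki and Schwer systolized these buildings, this determines all systolic groups of higher rank. In particular, no group acting geometrically on a thick building of type $(2,4,4)$ is quasi-isometric to a systolic group.
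\end{abstract}
\maketitle

\section{Introduction}

\emph{Systolic} complexes are the simply-connected flag simplicial complexes whose vertex links have no full cycles of length $4$ or $5$. Their theory is due to Januszkiewicz--\'Swi\k{a}tkowski \cite{JS} and Haglund \cite{H}, and goes back to the study of bridged graphs \cite{BC}. Groups admitting a geometric (proper and cocompact) action on such a complex are also called \emph{systolic}. Przytycki and Schwer \cite{PS} proved that groups acting geometrically on buildings of triangle type $(2,3,6)$ are systolic, while the Coxeter group of type $(2,4,4)$ is not.

In this article we show that their buildings account for all systolic groups of higher rank. Our buildings are simplicial and locally finite, but need not be thick. After a subdivision, the Euclidean plane, products of two leafless trees, and buildings of type $(3,3,3)$ all become buildings of type $(2,3,6)$.

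\begin{metathm}\label{A}
Every systolic group satisfies exactly one of the following.
\begin{enumerate}
\item It is virtually cyclic.
\item It is acylindrically hyperbolic.
\item It acts geometrically on a building of type $(2,3,6)$.
\end{enumerate}
\end{metathm}

An infinite finitely generated group is \emph{wide} if none of its asymptotic cones has a cut point. Dru\c{t}u, Spriano and Zbinden recently proved \emph{weak rank rigidity}: a systolic group is virtually cyclic, acylindrically hyperbolic, or wide \cite[Thm~1.1 and Cor~1.2]{DSZ}. Theorem~\ref{A} follows from their result and from our main theorem, whose proof is independent of \cite{DSZ}.

\begin{metathm}\label{B}
A wide group is systolic if and only if it acts geometrically on a building of type $(2,3,6)$.
\end{metathm}

In particular, wide systolic groups are CAT(0) groups. We also complete the classification of systolic lattices in thick irreducible Euclidean buildings.

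\begin{metathm}\label{C}
Let a group act geometrically on a thick irreducible Euclidean building $Z$ of dimension $\geq 2$. If $Z$ has type $(3,3,3)$ or $(2,3,6)$, then the group is systolic. Otherwise it is not quasi-isometric to any systolic group.
\end{metathm}

The first assertion is in \cite{PS}, and dimension $\geq 3$ was known \cite{JS2}. The new case is type $(2,4,4)$. The obstructions for triangle groups found in \cite{PS,Wi,KSS} disappear in finite index subgroups, whereas this one is invariant under quasi-isometry.

\medskip

\noindent\textbf{Earlier work.} Rank rigidity for manifolds is due to Ballmann \cite{B} and Burns--Spatzier \cite{BS}, and Ballmann and Buyalo conjectured it for CAT(0) spaces \cite{BBu}. It was proved for $2$--complexes by Ballmann and Brin \cite{BBr} and for cube complexes by Caprace and Sageev \cite{CS}. See \cite{R,St} for geodesically complete spaces of rank two.

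We borrow several ideas. Lemma~\ref{rows} is a variant of the characteristic discs of \cite{OP}. Lemma~\ref{extend} adapts the homological extension of geodesics along top-dimensional flats, as in \cite{BKS}. The use of regular directions follows \cite{KLP}, and the passage from a periodic half-plane to a flat is modelled on \cite{BBr}. Trees at the vertices of a spherical building go back to Tits \cite{T}. Struyve and Van Maldeghem \cite{SVM} construct a building from a generalized hexagon with a discrete valuation. A valuation encodes a base point, which we lack, so we give a separate construction.

\medskip

\noindent\textbf{Organization.} Section~\ref{sec:prelim} contains preliminaries. In Section~\ref{sec:convex} we show that along a flat every distance function is within $2$ of a maximum of six affine functions. In Section~\ref{sec:flats} we use this to compare flats and to define a graph at infinity. Section~\ref{sec:closing} contains a closing lemma, from which we deduce in Section~\ref{sec:hexagon} that a component of this graph is a generalized hexagon. We construct the building in Section~\ref{sec:building} and prove the theorems in Section~\ref{sec:proofs}. In the appendix (Section~\ref{sec:app}) we reconstruct a building from its trees at infinity.

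\medskip

\noindent\textbf{Discussion of assumptions.} The systolic complex may have any dimension. It need not be CAT(0) or geodesically complete, and we do not claim that it contains the building as a subcomplex. Non-thick buildings are needed in Theorems~\ref{A} and~\ref{B}, as the group $\Z^2$ shows. For the same reason thickness is needed in Theorem~\ref{C}.

\section{Systolic complexes}\label{sec:prelim}

In this section we fix notation and collect basic tools. Throughout, $G$ acts geometrically on a systolic complex $X$, so that $X$ is uniformly locally finite. We identify $X$ with its vertex set, with the edge-path metric $d$. The \emph{interval} $I(x,y)$ is the union of the geodesics from $x$ to $y$. A set is \emph{convex} if it contains the intervals between its points. We write $O(1)$ for a quantity bounded in terms of $X$ and of the constants in the current hypotheses.

Let $\E$ be the equilaterally triangulated plane and $\Lambda$ its vertex lattice. Its symmetry group $W$ is the Coxeter group of type $(2,3,6)$. Let $W_0$ be the stabilizer of $0$. The six \emph{mirrors} of $W_0$, three of which are lattice lines, consist of twelve \emph{singular rays} bounding twelve \emph{sectors}.

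The metric on $\Lambda$ comes from the norm $|p|=\max_{\sigma\in\Sigma}\sigma(p)$, where $\Sigma$ is a set of six linear forms. The balls $B(p,r)$ are hexagons. Each $\sigma\in\Sigma$ equals the norm on a cone $C_\sigma$ spanned by two unit vectors $e_+,e_-\in\Lambda$. We have $\sigma=\sigma_++\sigma_-$, where $\sigma_\pm\in\Sigma$ is the basis dual to $e_\pm$. Having fixed $\sigma$, we picture $u_\sigma=e_++e_-$ as pointing up and $e=e_+-e_-$ as pointing right, and we call the level lines of $\sigma$ \emph{rows}. For $\sigma,\sigma'\in\Sigma$, the form $\sigma+\sigma'$ is zero or has a mirror as its kernel. In particular, it does not change sign on any sector.

A \emph{patch} is an isometric embedding into $X$ of $\Lambda\cap\Omega$, for a convex $\Omega\subset\E$. If $\Omega=\E$, it is a \emph{flat}. Patches defined on larger and larger balls subconverge, modulo $G$, to a flat. Patches $F,F'$ are \emph{$C$--close} on $\Omega$ if $d(Fp,F'p)\leq C$ for $p\in\Omega$. They are \emph{twins} on $\Omega$, written $F\approx F'$, if $d(Fp,F'q)\leq 1$ for all $p,q\in\Omega$ with $|p-q|\leq 1$.

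A \emph{height function} is a function $d(y,\cdot)+c$ with $c\in\Z$, or a pointwise limit of such functions. A \emph{lower neighbour} of a vertex is a neighbour of smaller height. We use the following facts.

\begin{itemize}
\item[(S1)] $X$ has no full $4$--cycle. Sublevel sets of height functions are convex. If a height function is constant and not minimal on a simplex, then the common lower neighbours of its vertices span a nonempty simplex \cite[Prop~1.4, Cor~7.5, Lem~7.7]{JS}.
\item[(S2)] Full subcomplexes of $X$ are aspherical \cite[Thm~4.1]{JS}.
\item[(S3)] Any $x_1,x_2,x_3$ have a \emph{quasi-median} $x_1',x_2',x_3'$. This means that for some $k$ we have $d(x_i,x_j)=d(x_i,x_i')+k+d(x_j',x_j)$ and $d(x_i',x_j')=k$ for $i\neq j$, and every vertex of $I(x_i',x_j')$ is at distance $k$ from the third $x_l'$ \cite{BC}. In particular $d(z,I(x,y))\leq d(x,z)+d(z,y)-d(x,y)$.
\item[(S4)] If flats $F,F'$ are at finite Hausdorff distance, then $F\approx F'\circ w$ for some $w\in W$ \cite[Thm~5.4]{E}.
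\end{itemize}

Given a path $x_0,\dots,x_m$ in a level set of a height function, we can \emph{push it down} by choosing a common lower neighbour $z_i$ of each pair $x_{i-1},x_i$. By (S1), consecutive $z_i$ are equal or adjacent. Moreover, $z_1$ and $z_m$ are equal or adjacent to all lower neighbours of $x_0$ and $x_m$, respectively.

\begin{lemma}\label{push}
Let $f$ be a height function with $f(x)<f(q)$. Then some lower neighbour of $q$ lies in $I(q,x)$. Hence every lower neighbour $q'$ of $q$ satisfies $d(x,q')\leq d(x,q)$.
\end{lemma}
\begin{proof}
Push down the maximal initial part of a geodesic from $q$ to $x$ on which $f$ is constant.
\end{proof}

Let $f^\pm$ be height functions with $f^++f^-\geq 0$, and let $I=\{f^++f^-=0\}$. The \emph{layers} $I_k=\{f^-\leq k,\ f^+\leq -k\}$ are convex and partition $I$. This applies in particular to intervals.

\begin{lemma}\label{rows}
Every geodesic segment, ray or line in $I_0$ is the row $\sigma=0$ of a patch on which $f^\pm=\mp\sigma$. The patch is defined on a rhombus with lattice sides, on a wedge of angle $\frac{2\pi}{3}$, or on $\E$, respectively. In particular, two vertices of $I(x,y)$ at distance $k$ from $x$ are at distance $\leq k$ from each other.
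\end{lemma}
\begin{proof}
Pushing down a geodesic $(x_i)$ in $I_k$ with respect to $f^+$ gives a path $(z_i)$ in $I_{k+1}$. Pushing back with respect to $f^-$ shows that $d(x_{i-1},x_j)\leq d(z_i,z_j)+1$, so $(z_i)$ is a geodesic. Iterating in both directions gives a simplicial map with geodesic rows. It preserves $|p-q|$ when $q-p\in\pm C_\sigma$, because $f^\pm=\mp\sigma$.

For other pairs, move $p$ and $q$ diagonally towards the middle row, and horizontally away from each other, until they lie in one row. We can do this so that their rows get closer at each move. This preserves $|p-q|$, and by Lemma~\ref{push} it does not increase the distance in $X$.
\end{proof}

\begin{lemma}\label{hyp}
A convex set containing no image of a patch on $B(0,r)$ is $\delta$--hyperbolic, with $\delta=\delta(r)$.
\end{lemma}
\begin{proof}
By Lemma~\ref{rows}, the layers of its intervals are uniformly bounded. It remains to bound $k$ in (S3). Repeatedly pushing a geodesic from $x_1'$ to $x_2'$ towards $x_3'$ gives a simplicial map from the lattice triangle of side $k$. Each vertex lies on a path of length $k$ from any corner to the opposite side. So by (S3) the map preserves distances to the corners, and hence it is a patch.
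\end{proof}

A set $A\subset X$ is \emph{contracting} if, whenever $d(x,y)\leq d(x,A)$, the points of $A$ nearest to $x$ and to $y$ are at uniformly bounded distance.

\begin{lemma}\label{contr}
Suppose that intervals between points of $A$ lie in the $C$--neighbourhood of $A$, and that
\begin{equation}\label{gate}
d(y,b)\geq d(y,a)+d(a,b)-C
\end{equation}
whenever $a,b\in A$ and $a$ is nearest to $y$. Then $A$ is contracting. If moreover $G$ is wide and $A$ is unbounded and coarsely connected, then $A$ is coarsely dense.
\end{lemma}
\begin{proof}
Let $d(x,y)\leq d(x,A)$, and let $a,b\in A$ be nearest to $x,y$. Suppose that $d(a,b)\geq m+C$ for an integer $m>3C$. Then $d(x,b)-d(x,y)\geq d(x,b)-d(x,a)\geq m$. Hence quasi-medians provide $z\in I(b,x)\cap I(b,y)$ and $z'\in I(b,x)\cap I(b,a)$ at distance $m$ from $b$. By Lemma~\ref{rows} we have $d(z,z')\leq m$. But $b$ is nearest to $z$, and $z'$ is within $C$ of $A$, so \eqref{gate} gives $d(z,z')\geq 2m-3C$. This is a contradiction.

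If $A$ is not coarsely dense, choose $y_n$ with $d(y_n,A)=n$, a nearest point $a_n$, and $b_n\in A$ with $d(a_n,b_n)=n+O(1)$. A path from $y_n$ to $b_n$ avoiding the $\epsilon n$--ball at $a_n$ has a subpath that stays $\epsilon n/2$ away from $A$ and has projection of diameter $\geq\epsilon n/4$. Its length is thus at least quadratic in $n$. So the limit of $a_n$ is a cut point of an asymptotic cone, see \cite{DMS}.
\end{proof}

\section{Convexity along patches}\label{sec:convex}

In this section we prove the following.

\begin{prop}\label{convex}
There is a universal constant $K$ with the following property. Let $\Omega\subset\E$ be convex, let $F$ be a patch on the $K$--neighbourhood of $\Omega$, and let $f$ be a height function. Then there is a function $\hat f=\max_{\sigma\in\Sigma}(\sigma+c_\sigma)$ on $\Omega$, with $c_\sigma\in\Z\cup\{-\infty\}$, such that:
\begin{itemize}
\item[(i)] $\hat f\leq f\circ F\leq\hat f+2$ on $\Lambda\cap\Omega$;
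\item[(ii)] $f(Fp)=\hat f(p)$ if $\hat f$ is affine on $B(p,K)\subset\Omega$;
\item[(iii)] $\hat f(p)$ depends only on $F|_{B(p,K)}$, and does not change if $F$ is replaced by a twin on this ball.
\end{itemize}
\end{prop}

Below we suppress $F$ from the notation. We need two observations about $\Lambda$.

First, if a finite $A\subset\Lambda$ is closed under intervals and $q\notin A$, then some $\sigma$ \emph{separates} them, that is, $\sigma<\sigma(q)$ on $A$. Indeed, otherwise $A$ meets all three lattice lines through $q$. It then meets two lattice rays from $q$ at angle $\frac{2\pi}{3}$, which forces $q\in A$.

Second, each vertex of a ball is joined within the ball to the top side by a path along which $\sigma$ increases by $1$ at each step.

\begin{lemma}\label{extend}
If the patch is defined on $B=B(p,r)$ with $r\geq 2$, then for some $\sigma$ we have $f-\sigma\geq f(p)-\sigma(p)-2$ on $B$.
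\end{lemma}
\begin{proof}
We can assume that $f=d(y,\cdot)$. Let $\gamma$ be the boundary loop of $B$, and let $U$ be the union of the intervals $I(y,q)$ for $q\in\gamma$. The set $U$ contains the lower neighbours of its vertices. So by pushing down we can contract $\gamma$ in the full subcomplex spanned on $U$.

Suppose that $d(p,U)\geq 2$. Then the link of $p$ in the full subcomplex $Q$ spanned on $U\cup B$ is a hexagon. The two fillings of $\gamma$ form a sphere that is nonzero in $H_2(Q,Q-p)$, contradicting (S2). Thus $d(p,U)\leq 1$, which gives $q\in\gamma$ with $f(q)\geq f(p)+r-2$.

Let $\sigma$ separate $q$ from $B\cap\{f<f(q)\}$. Then $f\geq f(q)$ on $B\cap\{\sigma\geq\sigma(q)\}$. Since $f$ is $1$--Lipschitz, we obtain $f-\sigma\geq f(q)-\sigma(p)-r$ on all of $B$.
\end{proof}

We say that $\alpha=\sigma+c$ is \emph{active at $p$} if $f=\alpha$ at both $p$ and $p+3u_\sigma$.

\begin{lemma}\label{persist}
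Let $\alpha=\sigma+c$ be active at $p$, and let the patch be defined on a ball $B$ containing $p$ and $p+3u_\sigma$. Then $f\geq\alpha$ on $B$, with equality on $B\cap(p+C_\sigma)$.
\end{lemma}
\begin{proof}
Since $f$ is $1$--Lipschitz, we have $f\leq\alpha$ on the cone $p+C_\sigma$, with equality on the rhombus $I(p,p+3u_\sigma)$. Consider an upward lattice triangle $\Delta\subset B$ of side $3$, with rows $m_0m_1m_2m_3$, $a_0a_1a_2$, $b_0b_1$ and apex $t$. We claim that if $f$ equals $n,n+1,n+2$ on these three rows, then $f(t)=n+3$.

If $f(t)=n+1$, then $t$ and $a_0$ are non-adjacent lower neighbours of $b_0$, contradicting (S1). If $f(t)=n+2$, let $z$ be a common lower neighbour of $t,b_0,b_1$. It is adjacent to all the $a_i$, and to none of the $m_i$ since $d(t,m_i)=3$. Let $w$ be a common lower neighbour of $z,a_0,a_1$. It is adjacent to $m_0$ and $m_2$. The cycle $wza_2m_2$ forces $w$ to be adjacent to $a_2$, hence also to $m_3$. Thus $d(m_0,m_3)\leq 2$. This contradiction proves the claim.

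Start with the upper half $\Delta$ of the rhombus. The only form that can separate $t$ from a set containing $b_0,b_1$ is $\sigma$. Hence $f\geq\alpha(t)$ on $B\cap\{\sigma\geq\sigma(t)\}$, and so $f\geq\alpha$ on $B\cap\{\sigma\leq\sigma(t)\}$. Unless $t$ lies on the top side of $B$, one of the triangles $\Delta+e_\pm$ lies in $B$, and the claim applies to it. We conclude by induction.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{convex}]
The integer $f-\sigma$ is non-increasing in the direction $u_\sigma$. Hence:
\begin{itemize}
\item[($*$)] if $f-\sigma\geq f(p)-\sigma(p)-m$ on $B(p,6m+6)$, then some $\sigma+c$ is active at one of the points $p+3ju_\sigma$ with $0\leq j\leq m$.
\end{itemize}
For $x\in\Omega$, let $\hat f(x)$ be the maximum of $\alpha(x)$ over all $\alpha$ active at some point of $B(x,100)$. Assertion (i) follows from ($*$) and Lemmas~\ref{extend} and~\ref{persist}.

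Suppose that $\alpha=\sigma+c$ is active at a point of $B(x,200)$ and $\alpha(x)\geq\hat f(x)$. Then ($*$) applies with $m=4$ at a vertex nearest to $x$. By Lemma~\ref{persist}, the resulting active function equals $\alpha$. So replacing $100$ by $200$ does not change $\hat f$. Thus $\hat f$ is locally the maximum of a fixed finite family of functions $\sigma+c$. Hence it is convex on $\Omega$, and has the required form.

For (ii), apply ($*$) with $m=2$ at $p-12u_\sigma$, where $\sigma$ is the linear part of $\hat f$ near $p$, and use Lemma~\ref{persist}. For (iii), let $\alpha$ be active at $p$. A twin of an interior vertex $q$ of $p+C_\sigma$ has neighbours of heights $\alpha(q)\pm 1$, so it has height $\alpha(q)$. Thus $\alpha$ is active for the twin patch at $p+u_\sigma$.
\end{proof}

By Lemma~\ref{extend}, a height function cannot be constant on a large patch. So by Lemma~\ref{hyp} \emph{all layers are uniformly hyperbolic}.

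\section{Flats}\label{sec:flats}

In this section we describe the relative position of two flats. For a flat $F$ and $\sigma\in\Sigma$, consider the height function
\[
h_\sigma=h^F_\sigma=\lim_{n\to\infty}\big(d(\cdot,F(nu_\sigma))-2n\big)=\inf_{q\in\Lambda}\big(d(\cdot,Fq)-\sigma(q)\big).
\]
It satisfies $h_\sigma\circ F=-\sigma$. In Proposition~\ref{convex} for $\Omega=\E$, the constant $c_\sigma$ is the limit of $f\circ F-\sigma$ along $nu_\sigma$. For $f=d(y,\cdot)$ it equals $h_\sigma(y)$. For general $f$ it equals $\inf(f+h_\sigma)$. Thus for all flats $F,F'$ we have
\begin{align}
d(y,Fp)&=\max_\sigma\big(\sigma(p)+h_\sigma(y)\big)+O(1),\label{one}\\
d(Fp,F'p')&=\max_{\sigma,\sigma'}\big(\sigma(p)+\sigma'(p')+\inf(h^F_\sigma+h^{F'}_{\sigma'})\big)+O(1),\label{two}
\end{align}
where the infima might be $-\infty$. Setting $p'=p$ gives the following.

\begin{cor}\label{hull}
Up to $O(1)$, the function $p\mapsto d(Fp,F'p)$ is a maximum of affine functions, each of which is constant or has level lines parallel to a mirror. Consequently, for a sector $S$:
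\begin{itemize}
\item[(i)] if it is bounded on a set, then it is bounded on the convex hull of that set;
\item[(ii)] if it is bounded on a ray with direction in the interior of $S$, then it is bounded on $S$;
\item[(iii)] if it is at most $C$ at $p$ and $q$, then it is at most $C+O(1)$ on $(p+S)\cap(q-S)$.
\end{itemize}
\end{cor}

\begin{lemma}\label{twins}
For all $C,r$ there is $\rho$ such that if a patch $F$ maps $B(p,\rho)$ into the $C$--neighbourhood of a flat $F'$, then $F\approx F'\circ w$ on $B(p,r)$ for some $w\in W$. Moreover, if $F\approx F_1\approx\dots\approx F\circ w$ on $B(p,2K)$, then $w$ is trivial.
\end{lemma}
\begin{proof}
Counterexamples to the first assertion would subconverge to a counterexample to (S4). For the second, apply Proposition~\ref{convex}(iii) to $f=d(Fq,\cdot)$ for $q$ near $p$, where $\hat f=|\cdot-q|$.
\end{proof}

In particular $w$ is unique, so it stays constant as $p$ moves.

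\begin{lemma}\label{rough}
If $\varphi\colon\Lambda\to X$ satisfies $\big|d(\varphi p,\varphi q)-|p-q|\big|\leq C$ for all $p,q$, then $\varphi$ is $O(1)$--close to a flat.
\end{lemma}
\begin{proof}
Fix $\sigma$ and a large $n$. By (S3), the part of the row $k$ of $\varphi$ inside the rhombus $I(-nu_\sigma,nu_\sigma)$ lies within $O(1)$ of the corresponding layer of $I(\varphi(-nu_\sigma),\varphi(nu_\sigma))$. Join two vertices of the middle layer near $\varphi(\pm ne)$ by a geodesic, and apply Lemma~\ref{rows}.

The row $k$ of the resulting patch and the row $k$ of $\varphi$ are geodesics up to an additive error $O(1)$, and their endpoints are $O(|k|+1)$ apart. Since layers are hyperbolic, their central parts are $O(1)$--close. Letting $n\to\infty$ gives a flat each of whose rows is near the corresponding row of $\varphi$. The horizontal coordinate of a point is determined by its row and by its distances to far points of the row $0$. So the parametrizations agree up to $O(1)$.
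\end{proof}

\begin{lemma}\label{support}
Let $F$ be a flat, $y\in X$, and $\sigma\in\Sigma$. There are patches on arbitrarily large lattice triangles whose base is a segment in a row of $F$ and whose apex is at distance $h_{\sigma_+}(y)+h_{\sigma_-}(y)-h_\sigma(y)+O(1)$ from $y$. In particular $h_\sigma\leq h_{\sigma_+}+h_{\sigma_-}+O(1)$.
\end{lemma}
\begin{proof}
For large $n$, on the row $\sigma+h_\sigma(y)=n$ the maximum in \eqref{one} is attained by $\sigma$ along a segment of length $n-h_{\sigma_+}(y)-h_{\sigma_-}(y)+h_\sigma(y)$. Shorten this segment by $O(1)$. Then Proposition~\ref{convex}(ii) gives $d(y,F(\cdot))=\sigma+h_\sigma(y)$ on the whole triangle above it. If $b$ is the apex of that triangle, the segment lies in a layer of $I(y,Fb)$. Apply Lemma~\ref{rows}.
\end{proof}

\begin{lemma}\label{tripod}
Let $F$ be a flat and let $H\subset\E$ be a half-plane with boundary parallel to a mirror. Let $F'$ be a patch on $H$ that is $C$--close to $F$ along $\partial H$. Then one of the following holds.
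\begin{itemize}
\item $F'$ is $O(1)$--close to $F$ on $H$.
\item There is a half-plane $H'\subset H$, bounded by the axis of a reflection $s\in W$, such that $F'$ is $O(1)$--close to $F$ on $H-H'$, and some flat is $O(1)$--close to $F$ on $H'$ and to $F'\circ s$ on $sH'$.
\end{itemize}
\end{lemma}
\begin{proof}
Let $t$ be the Euclidean distance to $\partial H$. Put $\epsilon_\sigma=\hat h_\sigma+\sigma$, where $\hat h_\sigma$ is obtained from $h^F_\sigma$ and the patch $F'$. Since $\epsilon_\sigma$ is bounded along $\partial H$, each affine piece of $\hat h_\sigma$ has linear part $-\sigma$ or its mirror image.

Say that $\sigma$ \emph{points inwards} if its rate of increase $a_\sigma$ in the direction of $t$ is positive. For such $\sigma$ we get $\epsilon_\sigma=2a_\sigma\max(t-m_\sigma,0)+O(1)$, with $m_\sigma\in[0,\infty]$. For the other $\sigma$ we get $\epsilon_\sigma\leq O(1)$. By Lemma~\ref{support}, $\epsilon_\sigma\leq\epsilon_{\sigma_+}+\epsilon_{\sigma_-}+O(1)$ for all $\sigma$.

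If $\partial H$ is not a lattice direction, then two forms point inwards, and these inequalities say that the two functions $\epsilon_\sigma$ agree up to $O(1)$. Otherwise three forms $\tau,\tau_+,\tau_-$ point inwards, with $a_\tau=2a_{\tau_\pm}$. The inequalities then give $\epsilon_{\tau_\pm}\leq\epsilon_\tau+O(1)$ and $\epsilon_\tau\leq\epsilon_{\tau_+}+\epsilon_{\tau_-}+O(1)$. In both cases all the $m_\sigma$ are infinite, or all of them equal $m+O(1)$ for one finite $m$.

By \eqref{one} we have $d(F'p,Fq)=\max_\sigma(\sigma(q-p)+\epsilon_\sigma(p))+O(1)$. So $F'$ is $O(1)$--close to $F$ for $t\leq m$, and everywhere if the $m_\sigma$ are infinite. If $m$ is finite, take $H'=\{t\geq m\}$, adjusting $m$ by $O(1)$. For $p,q\in H'$ the same formula gives $d(F'p,Fq)=|q-sp|+O(1)$, and Lemma~\ref{rough} applies.
\end{proof}

\begin{defin}
For a flat $F$ and a singular ray $v$, let $F(v)$ be the image of $v$, considered up to finite Hausdorff distance. These are the vertices of a graph $L$. Whenever $v,v'$ bound a sector $S$, we join $F(v)$ and $F(v')$ by an edge, denoted by $F(S)$. Thus each flat determines a cycle $\partial F\subset L$ of length $12$.
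\end{defin}

A singular ray is a lattice ray exactly when some $\sigma$ vanishes on it. By Proposition~\ref{convex}, this happens exactly when some height function is bounded along its image in a flat. So the vertices of $L$ have two well-defined \emph{types}, and $L$ is bipartite.

If $\partial F$ and $\partial F'$ share a path, then we can precompose $F'$ with an element of $W_0$ so that this path corresponds to the same sectors in both flats. By Corollary~\ref{hull} and Lemma~\ref{twins}, after a further translation $F$ and $F'$ are twins on the union of these sectors, away from its boundary.

\section{The closing lemma}\label{sec:closing}

From now on $G$ is wide. Then $X$ contains a flat, since otherwise it would be hyperbolic \cite{P}. In this section we show that periodic sequences of overlapping flats are followed by genuine flats.

Fix $\sigma\in\Sigma$ and the sector $S$ spanned by $e_+$ and $u_\sigma$. The vectors $u_1=2e_++e_-$ and $u_2=3e_++e_-$ lie in the interior of $S$ and form a basis of $\Lambda$. Put $u=u_1+u_2$, and let $\xi=\frac12(\sigma_+-\sigma_-)$ be the horizontal coordinate. We will fix a large number $R$. Until we do so, the constants $O(1)$ are independent of $R$.

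\begin{defin}
A \emph{pointed flat} is a pair $(F,p)$ with $p\in\Lambda$. A \emph{step} replaces it by $(F,p+u_1)$ or $(F,p+u_2)$. A \emph{switch} replaces it by $(F',p)$, where $F'\approx F$ on $B(p,R)$. A \emph{ribbon} is a sequence $(F_i,p_i)_{i\in\Z}$ in which consecutive terms differ by a step or a switch, with infinitely many steps in both directions.

A ribbon is \emph{periodic} if $p_{i+m}=p_i+\lambda$ and $F_{i+m}(\cdot+\lambda)=gF_i$ for all $i$ and some $m>0$, $\lambda\in\Lambda$, $g\in G$. A flat $F$ is \emph{periodic} if for each $\mu$ in a finite index subgroup of $\Lambda$ there is a \emph{translation} $z\in G$ with $zF\approx F(\cdot+\mu)$.
\end{defin}

Given a ribbon, let $\ell$ be the polygonal line through the $p_i$. For a height function $f$, the functions $\hat f$ of the flats $F_i$ fit together along $\ell$, by Proposition~\ref{convex}(iii). The values of the six forms on $u_1$ are nonzero and distinct, and their values on $u_2$ come in the same order. Hence:
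\begin{itemize}
\item[(M)] $\ell$ splits into at most six arcs, on each of which $\hat f$ is a single affine function. Their slopes along $\ell$ are nonzero and increase from arc to arc. If $\ell\cap B(p_i,R/2)$ lies in one arc, then $\hat f$ is affine on $B(p_i,2cR)$, for a universal $c>0$.
\end{itemize}

\begin{prop}\label{closing}
If $R$ is large enough, then for each periodic ribbon there is a periodic flat $F$ with $d(Fp_i,F_ip_i)\leq 1$ for all $i$.
\end{prop}
\begin{proof}
Let $x_i=F_ip_i$. Apply (M) to $f=d(x_i,\cdot)$. Together with Proposition~\ref{convex}(ii), this gives $d(x_i,x_j)=\sigma(p_j-p_i)$ whenever $p_j$ is far enough ahead of $p_i$. Hence the limits
\[
h^\pm=\lim_{j\to\pm\infty}\big(d(\cdot,x_j)\mp\sigma(p_j)\big)
\]
exist. They satisfy $h^++h^-\geq 0$, and $h^\pm\circ F_i=\mp\sigma$ on $B(p_i,cR)$. Let $I$ and $I_k$ be the corresponding set and layers. The element $g$ maps $I_k$ to $I_{k+n}$, where $n=\sigma(\lambda)$. The layers are convex, uniformly hyperbolic, and at finite Hausdorff distance from each other. So they have a common Gromov boundary $\partial$, on which $g$ acts.

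\smallskip
\emph{Step 1: $\partial\neq\emptyset$.} Otherwise the layers are bounded, so intervals between points of $A=\{x_i\}$ stay in a bounded neighbourhood of $A$. Let $a,b\in A$, with $a$ nearest to $y$. Choose $a'\in I(a,y)\cap I(a,b)$ farthest from $a$, and then $b'\in I(b,y)\cap I(b,a')$ farthest from $b$. By Lemma~\ref{push} and (S1), the function $d(y,\cdot)$ is constant on $I(a',b')$. So $d(a',b')$ is bounded, by (M). The distance $d(a,a')$ is bounded because $a$ is nearest to $y$. This gives \eqref{gate}, and so $A$ is coarsely dense by Lemma~\ref{contr}. This is impossible, since $X$ contains a flat.

\smallskip
\emph{Step 2: $\partial$ has at least two points.} Suppose that it has only one. Let $V$ be the patch on a wedge obtained from a ray in $I_0$ by Lemma~\ref{rows}. Each row of $gV$ is eventually $O(1)$--close to a row of $V$, and $g$ moves the vertices $V(je)$ a bounded distance. Choose $k_j\in G$ such that the $k_jV(je)$ lie in a finite set. Along a subsequence, $k_jgk_j^{-1}$ is constant and the patches $k_jV(\cdot+je)$ converge to a flat. Translating it back, we obtain a flat $F$ at finite Hausdorff distance from $gF$. By (S4), $g^2F\approx F(\cdot+\mu)$ for some $\mu\in\Lambda$, and $|\mu|=2n$.

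If $\tau(\mu)=0$ for some $\tau\in\Sigma$, then $h^F_\tau$ is bounded on the $x_i$, contradicting (M). So $\mu$ lies in the interior of some $C_\tau$. Since $h^\pm\circ g=h^\pm\mp n$, on $F$ the functions $\hat h^\pm$ are affine with linear parts $\mp\tau$. Thus $h^++h^-$ is bounded on $F$. By (S3), the line $\tau=0$ of $F$ lies in a bounded neighbourhood of $I_0$. It gives two points of $\partial$.

\smallskip
\emph{Step 3: left and right ends.} Let $\varepsilon\in\partial$. Let $V$ be the patch obtained from a ray in $I_0$ converging to $\varepsilon$, with this ray pointing right. For $x\in I_k$, let $b_\varepsilon(x)$ be the limit of $d(x,Vq)-\xi(q)$ as $q\to\infty$ along the row $k$. This is a Busemann function of $\varepsilon$ on $I_k$. Consider the height functions
\[
h_1=\inf_q\big(d(\cdot,Vq)-\sigma_+(q)\big),\qquad h_2=\inf_q\big(d(\cdot,Vq)+\sigma_-(q)\big).
\]
Moving $q$ diagonally to the right into the row $k$ does not increase either expression at $x\in I_k$. Indeed, for one of them this is the triangle inequality, and for the other it is Lemma~\ref{push}. Hence $h_1=b_\varepsilon-\frac k2$ and $h_2=b_\varepsilon+\frac k2$ on $I_k$.

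In particular $h_2=h_1+\sigma$ along the ribbon. So every affine piece of $\hat h_1$ has a linear part $\tau$ with $\tau+\sigma\in\Sigma$, that is, $\tau=-\sigma_\pm$. By (M), near the whole of $\ell$ we have
\[
b_\varepsilon=\max(c_1-\xi,\ c_2+\xi)+O(1)
\]
for constants $c_1,c_2$, one of which might be $-\infty$. Call $\varepsilon$ \emph{right} if $c_2=-\infty$, \emph{left} if $c_1=-\infty$, and \emph{mixed} otherwise.

Choose $g$--equivariantly segments $J_k\subset I_k$ of length $cR$ in the rows of the ribbon, centred near $\ell$. By hyperbolicity, $\varepsilon$ is right if and only if for every $k$ a ray from the left endpoint of $J_k$ to $\varepsilon$ passes within $O(1)$ of the right endpoint. So being right is a closed, $g$--invariant condition that does not depend on $V$, and similarly for being left. A mixed end satisfies the condition for being right when $k\ll 0$, and the condition for being left when $k\gg 0$. Hence if $\varepsilon$ is mixed, the ends $g^j\varepsilon$ accumulate at a right end as $j\to\infty$, and at a left end as $j\to-\infty$.

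Two distinct ends $\varepsilon,\varepsilon'$ are joined by a line in $I_0$. Taking both wedges in the resulting flat, we get $b_\varepsilon+b_{\varepsilon'}\geq 0$ on $I$. Since $\xi$ is unbounded in both directions along $\ell$, the two ends cannot be both right or both left. Together with Step 2, this shows that there is exactly one right end and exactly one left end.

\smallskip
\emph{Step 4: the flat.} Let $F$ be the flat obtained from a line joining these two ends. The central part of each $J_k$ lies within $O(1)$ of $F$. For large $R$, Lemma~\ref{twins} gives $F_i\approx F\circ w$ on $B(p_i,3K)$, with $w$ independent of $i$. Replace $F$ by $F\circ w$. Since $g$ fixes both ends, $gF\approx F(\cdot+\lambda)$.

The element $g$ moves all the vertices $F(je)$ a bounded distance. So, as in Step 2, there is $z\in G$ commuting with $g$ such that $zF(je)=F(j'e)$, with $|j-j'|$ large. The flats $zF$ and $F$ are at bounded distance along the line $\R\lambda$, hence everywhere by Corollary~\ref{hull}. Thus $z$ is a translation of $F$ by $(j'-j)e+O(1)$, and $F$ is periodic.
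\end{proof}

We now fix $R$. Write $(F,p)\preceq(F',p')$ if steps and switches lead from $(F,p)$ to $(gF'(\cdot+q),p'-q)$ for some $g\in G$ and $q\in\Lambda$. We call the equivalence classes of this preorder simply \emph{classes}.

There are finitely many classes, since the class of $(F,p)$ depends only on $F|_{B(p,R)}$ modulo $G$. For large $n$, the class of $(F,p+nu)$ is independent of $n$ and $p$. We call it the \emph{future} of $F$. It depends only on the edge $F(S)$. The \emph{past} of $F$ is defined using $-u$, and depends only on $F(-S)$. If $F$ is periodic, then all the $(F,p)$ lie in one class.

\begin{cor}\label{shadow}
\begin{itemize}
\item[(i)] If all the terms of a ribbon lie in one class, then some flat $F$ satisfies $d(Fp_i,F_ip_i)\leq 1$ for all $i$.
\item[(ii)] Suppose that all the pointed flats on $F$ and $F'$ lie in one class. Then for all $p,p',r$ there is a periodic flat that is a twin of $F$ on $B(p,r)$ and, up to $G$ and a translation of $\Lambda$, a twin of $F'$ on $B(p',r)$.
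\end{itemize}
\end{cor}
\begin{proof}
A finite sequence of steps and switches within one class extends to a periodic ribbon. For (i), apply Proposition~\ref{closing} to longer and longer parts of the ribbon, and pass to a limit. For (ii), use a sequence containing long runs in the direction $u$ through $(F,p)$ and through $(F',p')$. Then apply Corollary~\ref{hull}(iii) and Lemma~\ref{twins}.
\end{proof}

\section{The hexagon at infinity}\label{sec:hexagon}

A \emph{generalized hexagon} is a bipartite graph of diameter $6$ and girth $12$ with all valences $\geq 2$. Its cycles of length $12$ are \emph{apartments}, and vertices at distance $6$ are \emph{opposite}. In this section we prove the following.

\begin{thm}\label{hexagon}
Some component $L_0$ of $L$ is a generalized hexagon. Each of its apartments is the boundary of a flat, and one of these flats is periodic. If $\partial F\subset L_0$ and a flat $F'$ is a twin of $F$ on a ball of radius $R$, then $\partial F'\subset L_0$.
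\end{thm}

Fix a class $\B$ that is maximal with respect to $\preceq$. A flat $F$ is \emph{positive} if all $(F,p)$ lie in $\B$, or equivalently if its past is $\B$. We then call $F(-S)$ a \emph{source}. If $(F,p)\in\B$, then a limit modulo $G$ of the flats $F(\cdot+p+nu)$ is positive. So sources exist. Let $L_0$ be a component containing a source.

If $F$ is positive and $F'\approx F$ on a ball of radius $R$, then some ribbon runs first in $F$ and then in $F'$. Corollaries~\ref{shadow}(i) and~\ref{hull}(ii) give a flat whose boundary contains $F(-S)$ and $F'(S)$. Thus
\begin{equation}\label{same}
\partial F\text{ and }\partial F'\text{ lie in the same component of }L.
\end{equation}

The mirror containing a singular ray $v$ separates $-S$ from $S$. So it makes sense to speak of the two sides of $v$.

\begin{lemma}\label{glue}
Let $F(v)=F'(v)$. Suppose that the edge of $\partial F$ at this vertex on the side of $-S$ differs from the edge of $\partial F'$ on the side of $S$. Suppose also that $F$ is positive, or that the past of $F$ is the future of $F'$. Then there is a flat $F''$ with $F''(-S)=F(-S)$ whose boundary contains the path in $\partial F$ from $F(-S)$ to $F(v)$ and the path in $\partial F'$ from $F'(v)$ to $F'(S)$.
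\end{lemma}
\begin{proof}
Let $s$ be the reflection fixing $v$, and let $H\supset-S$ be the half-plane bounded by its mirror. The flats $F$ and $F'\circ s$ are at bounded distance along $v$, but not on the adjacent sector in $H$. By Corollary~\ref{hull}, their distance on $H$ is bounded below by an increasing linear function of the distance to $\partial H$.

Translate along $v$ and pass to a limit modulo $G$. The second alternative of Lemma~\ref{tripod} applies to the limit flats. Using Lemma~\ref{twins}, we obtain points $q_j\to\infty$ on $v$ and ribbons of the following form. The $j$th ribbon runs in $F$, passes through one further flat at bounded distance from $q_j$, and then runs in $F'$, reparametrized by a bounded translation.

By our hypothesis, all the terms of each ribbon lie in one class. Let $F_j''$ be the flat given by Corollary~\ref{shadow}(i). By Corollary~\ref{hull}(ii), we have $F''_j(-S)=F(-S)$ and $F_j''(S)=F'(S)$. So by Corollary~\ref{hull}(i) and (S4), all the $F_j''$ are twins up to translations. These translations are uniformly bounded, since all the $F''_j$ follow $F$ far out in $-S$. Hence $F''=F_1''$ is at bounded distance from $F$ at all the $q_j$. Thus $F''(v)=F(v)$, and the lemma follows from Corollary~\ref{hull}(i).
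\end{proof}

All paths below are without backtracking. Applying Lemma~\ref{glue} one edge at a time gives the first assertion of the next corollary. The second follows by induction on the distance from the source.

\begin{cor}\label{source}
Every path of length $\leq 7$ whose first edge is a source $c$ lies in $\partial F$, for a positive flat $F$ with $F(-S)=c$. If $c\subset L_0$, then every edge of $L_0$ lies in the boundary of such a flat.
\end{cor}

By Corollary~\ref{shadow}(ii), if periodic flats $F,F'$ lie in the same class, then so do $F\circ w$ and $F'\circ w$ for each $w\in W_0$. Thus $W_0$ acts on the right on the set of classes containing periodic flats. By the same corollary, each ball of a positive flat $F$ has a twin in a positive periodic flat. So all pointed flats on $F\circ w$ lie in $\B w$. Let $\Gamma\subset W_0$ be the stabilizer of $\B$.

Define the \emph{label} $\lambda(c)$ of an edge $c\subset L_0$ as the future of any flat $F$ with $F(S)=c$. For a positive flat $F$ we have $\lambda(F(wS))=\B w$. Since every edge lies in such a flat, the past of a flat $F$ with $F(-S)=c$ is $\lambda(c)\cdot(-1)$. In particular, the sources in the boundary of a positive flat $F$ are exactly the edges $F(-\gamma S)$ with $\gamma\in\Gamma$.

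For a vertex $y\in L_0$, let $s_y\in W_0$ be the reflection in the side of $S$ that has the type of $y$.

\begin{lemma}\label{labels}
If $c,c'$ are distinct edges at a vertex $y\in L_0$, then $\lambda(c')=\lambda(c)s_y$.
\end{lemma}
\begin{proof}
Call an edge at $y$ an \emph{entry} if it lies on the side of $-S$ in some positive flat through $y$. If $c$ is an entry, then by Corollary~\ref{source} the edges $c,c'$ lie in a common positive flat, and the formula holds. This proves the lemma if $y$ has valence $2$. It also proves it if there are two entries: comparing them with a third edge shows that all labels at $y$ are equal and fixed by $s_y$. So suppose that $y$ has valence $\geq 3$ and a unique entry. We will reach a contradiction.

Let $F$ be positive, with $F(v)=y$. All the $F\circ\gamma$ with $\gamma\in\Gamma$ are positive, so all the sectors $-\gamma S$ lie on one side of $v$. Hence $\Gamma$ contains no nontrivial rotation, and $|\Gamma|\leq 2$. We claim that there is a singular ray $\eta$, not parallel to $v$, such that $F'(\eta)=F(\eta)$ for all positive flats $F'$ with $\partial F'\subset L_0$.

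If $\Gamma$ is trivial, then by Corollary~\ref{source} there is only one source in $L_0$, and we take for $\eta$ a side of $-S$. Otherwise $\Gamma=\{1,s\}$ for a reflection $s$. Let $\eta$ be the ray fixed by $s$ for which the path from $\eta$ to $-S$, including $-S$, has $j\leq 3$ edges. Put $o=F(\eta)$.

Each source $c\subset L_0$ is $F''(-S)$ for a positive flat $F''$ containing a given edge of $\partial F$ at $o$. Comparing the labels of that edge gives $F''(\eta)=o$. So there is a path of length $j$ from $o$ ending with $c$. Do this for the two sources in $\partial F'$, concatenate the two paths, and cancel any backtracking. We get a path of length $\leq 2j\leq 6$ whose extreme edges are distinct sources. By Corollary~\ref{source} it lies in a positive flat, where it must be the shorter arc containing the two sources. So nothing was cancelled, and $o$ is the midpoint of this arc. By Corollary~\ref{hull}(i) the arc lies in $\partial F'$. This proves the claim.

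By Corollary~\ref{source}, there are positive flats $F_1,F_2$ that agree at infinity with $F$ from $-S$ to $v$, and continue with distinct edges at $y$. Far along $v$, their distance is bounded on one side of $v$ and grows linearly on the other. By Corollary~\ref{shadow}(ii), we can replace them by positive periodic flats that are their twins on a huge ball centred far along $v$. The new boundaries lie in $L_0$, by \eqref{same}. Now $d(F_1p,F_2p)$ varies by an arbitrarily large amount along a segment parallel to $\eta$.

Let $z_1,z_2$ be translations of $F_1,F_2$ by the same vector in the direction $\eta$. Since $F_1(\eta)=F_2(\eta)$, the elements $z_1^{-m}z_2^m$ with $m\geq 0$ form a finite set. Hence $z_1^m=z_2^m$ for some $m>0$, and so $F_1,F_2$ are at bounded distance along the whole line $\R\eta$. By Corollary~\ref{hull}, their distance is constant up to $O(1)$ along every line parallel to $\eta$. This is a contradiction.
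\end{proof}

\begin{proof}[Proof of Theorem~\ref{hexagon}]
By Lemma~\ref{labels}, if a path of length $7$ in $L_0$ has extreme edges $c,c'$, then $\lambda(c')=\lambda(c)\cdot(-1)$. So the hypothesis on the past and the future in Lemma~\ref{glue} always holds in $L_0$. Applying that lemma one edge at a time, we see that every path of length $\leq 7$ in $L_0$ lies in the boundary of a flat. Hence $L_0$ has diameter $\leq 6$.

By Corollary~\ref{hull}(i), two paths of the same length $\leq 5$ with the same endpoints coincide. So $L_0$ has girth $12$, and each apartment is the boundary of a flat. A periodic one is given by Corollary~\ref{shadow}(ii) and \eqref{same}. Finally, all labels occur in each apartment, so each apartment contains a source. Thus the last assertion follows from \eqref{same}.
\end{proof}

\section{The building}\label{sec:building}

Let $Y\subset X$ be the union of the flats with boundary in $L_0$, and let $G_0\subset G$ be the stabilizer of $L_0$. By Theorem~\ref{hexagon}, this family of flats is closed under limits, and $G_0$ acts cocompactly on $Y$. In this section we prove the following.

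\begin{thm}\label{building}
The group $G_0$ acts geometrically on a building of type $(2,3,6)$. Any two points of $Y$ lie within $O(1)$ of a common flat with boundary in $L_0$.
\end{thm}

Fix a vertex $y\in L_0$, and let $N$ be the set of edges at $y$. By Lemma~\ref{twins}, the domains of all the flats containing an edge $a$ are canonically identified, by elements of $W$, with a single plane $\E_a$. For $a\in N$, choose Euclidean coordinates on $\E_a$ with origin at a vertex. Let $l_a$ be the coordinate in the direction of $y$, and let $t_a$ be the perpendicular one, increasing into $a$.

On a flat containing distinct $a,b\in N$, the functions
\[
k(a,b)=t_a+t_b,\qquad\omega(a,b)=l_a-l_b
\]
are constant, and they do not depend on the flat. The \emph{cross ratios} $k(a,b)+k(c,d)-k(a,d)-k(c,b)$ and the \emph{holonomy} $\hol(a,b,c)=\omega(a,b)+\omega(b,c)+\omega(c,a)$ do not depend on the origins.

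Let $y'$ be opposite to $y$. The paths of length $6$ from $y$ to $y'$ define a bijection between the edges at $y$ and the edges at $y'$, called a \emph{perspectivity}. It identifies the corresponding planes, so it preserves cross ratios and changes the sign of the holonomy.

Let $F_{ab}$ be a flat through $y,y',a,b$, and put $m(a;b,c)=\frac12(k(a,b)+k(a,c)-k(b,c))$. Apply Lemma~\ref{tripod} to $F_{ab}$ and $F_{ac}$. The third flat that it provides is a twin of $F_{bc}$, and comparing coordinates gives:
\begin{itemize}
\item[(T)] The holonomy is $O(1)$. The flats $F_{ab},F_{ac}$ are twins where $t_a\geq m(a;b,c)+O(1)$. Where $t_a\leq m(a;b,c)$, the distance from a point of $F_{ab}$ to the flat $F_{ac}$ grows linearly with $m(a;b,c)-t_a$.
\end{itemize}

Suppose that $m(a;b,a')-m(a;b,c)$ exceeds a suitable constant. Then (T) provides a wide strip, between these two values of $t_a$, on which $F_{ab}\approx F_{a'b}\approx F_{a'c}\approx F_{ac}\approx F_{ab}$. By Lemma~\ref{twins}, the composition of these four identifications is trivial. This means that
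\begin{equation}\label{local}
\begin{aligned}
k(a,b)-k(a',b)&=k(a,c)-k(a',c),\\
\omega(a,b)-\omega(a',b)&=\omega(a,c)-\omega(a',c).
\end{aligned}
\end{equation}

\begin{lemma}\label{tree}
Suppose that $|N|\geq 3$. There is a leafless simplicial tree $T$ of bounded valence, with $\partial T=N$, such that the cross ratios agree up to $O(1)$ with those of twice the Gromov product of $T$, after a rescaling.
\end{lemma}
\begin{proof}
Fix $\infty\in N$ and put $(a|b)=-m(\infty;a,b)$. These numbers lie in a discrete subgroup of $\R$. By \eqref{local}, there is $C$ such that $(a|a')\geq(a|c)+C$ implies $(a'|c)=(a|c)$. Hence for every chain $a_0,\dots,a_n$ we have $(a_0|a_n)\geq\min_i(a_i|a_{i+1})-C$. The supremum of this minimum over all chains from $a$ to $b$ is thus within $C$ of $(a|b)$. It satisfies the ultrametric inequality, so it is the Gromov product, based at the end $\infty$, of a tree $T$.

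By (T), distinct branches at a vertex of $T$ give distinct vertices in a ball of $X$ of bounded radius. So $T$ has bounded valence. If a sequence $a_j\in N$ converges in $\partial T-\{\infty\}$, then a limit of the flats $F_{\infty a_j}$ gives a limit in $N$. So $\partial T=N$.
\end{proof}

Consequently, the permutations of $N$ preserving cross ratios quasi-act on $T$. We will use the theorem of Mosher, Sageev and Whyte \cite[Thm~1]{MSW}: a cobounded quasi-action on a bushy tree of bounded valence is quasiconjugate to an isometric action on another such tree. Here \emph{bushy} means that every point is at bounded distance from a vertex with at least three unbounded branches.

By \cite[Thm~1.6.2]{VM}, the graph $L_0$ is a single cycle, or a union of at least three paths joining two vertices, or a subdivision of a thick generalized $n$--gon with $n\in\{2,3,6\}$. In the cases $n=3,6$ we call $L_0$ \emph{irreducible}. There the errors in (T) and Lemma~\ref{tree} disappear.

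\begin{prop}\label{exact}
Suppose that $L_0$ is irreducible and $|N|\geq 3$. Then the holonomy vanishes, and the cross ratios are exactly those of twice the Gromov product of a metric tree with boundary $N$.
\end{prop}
\begin{proof}
Using a perspectivity, we can assume that $y$ lies in the boundary of a periodic flat. Let $\Pi$ be the group of permutations of $N$ preserving cross ratios and holonomy.

We first recall why $\Pi$ is $2$--transitive, cf.\ \cite[\S1.5]{VM}. Work in the thick $n$--gon. Let $w$ be a neighbour of $y$, and let $y_1\neq y$ be a neighbour of $w$. Let $a,a_1$ be edges at $y,y_1$ not containing $w$. The path $a,yw,wy_1,a_1$ lies in an apartment. Let $z$ be a neighbour, outside this apartment, of the vertex opposite to $w$. The two perspectivities $y\to z\to y_1$ map $yw$ to $y_1w$ and $a$ to $a_1$. Composing one such map with the inverse of another, we see that the stabilizer of $yw$ in $\Pi$ is transitive on the remaining edges.

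A translation of the periodic flat perpendicular to $y$ gives an element of $\Pi$ that shifts a line of $T$. This line has a branch point. By $2$--transitivity, $T$ is bushy and the quasi-action of $\Pi$ is cobounded. So $\Pi$ acts on a locally finite tree $T'$ with $\partial T'=N$, and we can assume that all its valences are $\geq 3$. Let $\overline\Pi$ be the closure of $\Pi$ in $\mathrm{Aut}(T')$.

Split $N$ into two nonempty open sets, and choose a reference edge in each. For each $a\in N$, transport the origin to $\E_a$ from the reference edge of the other set. By \eqref{local}, the functions $k$ and $\omega$ are then locally constant on pairs of distinct edges. In particular $\overline\Pi$ preserves cross ratios and holonomy.

Since $\overline\Pi$ is closed and $2$--transitive on $\partial T'$, each vertex stabilizer $\overline\Pi_x$ is transitive on each sphere centred at $x$ \cite[Lem~3.1.1]{BM}. Applying this at $x$, and then at an endpoint, shows that $\overline\Pi_x$ is transitive on the oriented segments of a given length with midpoint $x$. By compactness, it is transitive on the oriented lines through $x$.

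Average $k$ and $\omega$ over $\overline\Pi_x$. This changes neither the cross ratios nor the holonomy, and makes both functions constant on the lines through $x$. For $\omega$ the constant is $0$, by antisymmetry. Taking for $x$ the centre of $a,b,c$ gives $\hol(a,b,c)=0$.

Now fix $a\neq c$ and put $\mu(b)=k(a,b)-k(c,b)$. If $b,d$ leave the line $ac$ at the same vertex $x$, then averaging over $\overline\Pi_x$ gives $\mu(b)=\mu(d)$. So $\mu$ is a function on the vertices of that line. The line can be reversed about each of its vertices by an element of $\overline\Pi$, so $\mu$ is affine. By Lemma~\ref{tree}, $\mu$ increases towards $a$. By $2$--transitivity, its slope does not depend on the line. Thus the cross ratios $\mu(b)-\mu(d)$ are those of a rescaled copy of $T'$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{building}]
First suppose that $L_0$ is irreducible or a cycle. Since the holonomy vanishes, for each vertex $y$ the functions $-l_a$ define, after adding constants, a single affine function $x_y$ on all the flats through $y$. By Proposition~\ref{exact}, the hypotheses of Theorem~\ref{recon} in the appendix are satisfied. We obtain a building $Z$ with an action of $G_0$, whose apartments are the domains of our flats, and each $x_y$ extends to $Z$.

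Let $y=F(\R_+u_\sigma)$. Flats sharing an edge at $y$ are twins far out in its sector, and any two edges at $y$ lie in a common flat. So up to an additive constant, $h^F_\sigma$ depends only on $y$. On the flats through $y$ it is a multiple of $x_y$, and we normalize it accordingly. By the formula in Theorem~\ref{recon} and the beginning of Section~\ref{sec:flats}, the extension of $x_y$ to any other flat is the same multiple of $\hat h^F_\sigma$.

Thus, by \eqref{one}, the distance $d(Fp,F'q)$ equals, up to $O(1)$ and a fixed factor, the supremum of $|x_y(p)-x_y(q)|$ over the vertices $y$ of this type. On each apartment of $Z$ this supremum is a multiple of our norm. Hence $p\mapsto Fp$ gives a coarsely well-defined and coarsely equivariant quasi-isometry $Z\to Y$. In particular, any two points of $Y$ are near a common flat. If an edge of $Z$ lay in infinitely many triangles, then a ball in $Z$ would contain infinitely many points pairwise far apart. So $Z$ is locally finite, and the action is geometric.

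In the two remaining cases, $L_0$ subdivides a thick complete bipartite graph with parts $V_1,V_2$, or it consists of paths joining the two vertices of a set $V_1$. The vertices of $V_1$ are pairwise opposite, and perspectivities identify their sets of edges consistently. So Lemma~\ref{tree} gives a single tree $T_1$. The coordinate $t$ projects each flat to a line of $T_1$, by a map $\pi_1$ defined up to $O(1)$. In the first case, $V_2$ similarly gives $T_2$ and $\pi_2$. In the second case, let $T_2=\R$. By (T) we can choose the origins so that $\omega$ is bounded, and we let $\pi_2$ be the coordinate $l$.

Up to twins, flats correspond to pairs of lines in $T_1$ and $T_2$. Suppose that we change one end of one line. By (T), over the common ray the two flats are $O(1)$--close, at points with nearly equal projections. After at most four such changes, we see that $Fp$ is near the corresponding point of any flat whose lines pass through $\pi_1(p)$ and $\pi_2(p)$. So any two points of $Y$ are near a common flat, and $(\pi_1,\pi_2)\colon Y\to T_1\times T_2$ is a quasi-isometry. In particular $G_0$ is finitely generated.

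The sets $V_1,V_2$ have different types, so $G_0$ quasi-acts coboundedly on each factor. The factors coming from Lemma~\ref{tree} are then bushy, and we replace them by leafless trees $T_i'$ with isometric actions. In the first case, $G_0$ acts geometrically on $T_1'\times T_2'$.

In the second case, let $z$ be a translation of a periodic flat towards $y\in V_1$. If $g$ fixes $y$, then the elements $z^{-m}gz^m$ with $m\geq 0$ form a finite set, so $g$ commutes with a power of $z$. After passing to a power, we can thus assume that $z$ is central in the stabilizer of $y$, which has index $\leq 2$. If $g$ does not fix $y$, then $gzg^{-1}z$ has bounded orbits. So after passing to a further power, $\langle z\rangle$ is normal.

The element $z$ acts trivially on $T_1'$, and $Q=G_0/\langle z\rangle$ acts on $T_1'$ geometrically. So $Q$ is virtually free, and $H^2(Q;\langle z\rangle\otimes\mathbb Q)=0$. Hence there is a homomorphism $G_0\to\mathrm{Isom}(\R)$ with discrete image that maps $z$ to a nontrivial translation. Then $G_0$ acts geometrically on $T_1'\times T_2'$, where $T_2'=\R$.

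In both cases, subdivide the trees so that there are no inversions. Identify each square of the product, respecting the bipartitions, with a fixed rectangle in $\E$ bounded by axes of reflections in $W$. Subdividing along all such axes gives a building of type $(2,3,6)$.
\end{proof}

\section{Proofs of the theorems}\label{sec:proofs}

In this section we show that $G_0=G$, and we deduce the results stated in the introduction. By a \emph{flat of $Y$} we mean a flat with boundary in $L_0$.

\begin{lemma}\label{absorb}
For each $C$ there is $M$ with the following property. If a patch on a lattice triangle maps a segment of length $M$ of its base within distance $C$ of a lattice line in a flat of $Y$, then its image lies within distance $M$ of $Y$.
\end{lemma}
\begin{proof}
By compactness, there is $\rho$ such that every patch on $B(p,\rho)$ agrees with a flat on $B(p,R+1)$. Suppose that the triangle is a twin of a flat of $Y$ on some ball of radius $\rho$. Move this ball through the triangle one edge at a time. By Theorem~\ref{hexagon}, all the flats that we meet are flats of $Y$, and the conclusion follows.

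Counterexamples with $M\to\infty$ would subconverge, modulo $G_0$, to a patch on a half-plane whose boundary is close to a lattice line in a flat of $Y$. By Lemma~\ref{tripod}, a half-plane of this patch is close to a flat of $Y$. Then Lemma~\ref{twins} provides a ball as above, which is a contradiction.
\end{proof}

\begin{prop}\label{all}
We have $L_0=L$, and hence $G_0=G$.
\end{prop}
\begin{proof}
We verify the hypotheses of Lemma~\ref{contr} for $Y$. Let $a,b\in Y$. By Theorem~\ref{building}, they are near points $Fp,Fq$ of a flat of $Y$. Say $q-p\in C_\sigma$.

By (S3), each $z\in I(a,b)$ is near a vertex $z'$ of $I(F(p-nu_\sigma),F(q+nu_\sigma))$. For large $n$, the layer of $z'$ contains a long segment of a row of $F$. By hyperbolicity, a geodesic from $z'$ to one of the ends of this segment follows it for a long time. By Lemma~\ref{rows}, this geodesic is the base of a triangular patch. So $z'$ is near $Y$, by Lemma~\ref{absorb}.

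Now let $a$ be nearest to $y$, put $m=d(y,Y)$, and assume that $p=0$. Then $h_\tau(y)\leq m+O(1)$ for all $\tau\in\Sigma$. By Lemmas~\ref{support} and~\ref{absorb}, we have
\[
h_{\tau_+}(y)+h_{\tau_-}(y)-h_\tau(y)\geq m-O(1).
\]
Summing over $\tau$ gives $\sum_\tau h_\tau(y)\geq 6m-O(1)$. So $h_\tau(y)=m+O(1)$ for all $\tau$, and \eqref{one} gives \eqref{gate}. Thus $Y$ is coarsely dense.

Let $F'$ be any flat. Let $z\in I(F'(-ne),F'(ne))$ be at distance $n+j$ from $F'(-ne)$. Then $h^{F'}_\tau(z)\leq-\tau(je)$ for all $\tau$. Indeed, for $\tau(e)=\pm 1$ this is the triangle inequality, and for $\tau(e)=0$ it is (S1). So $z$ is within $O(1)$ of $F'(je)$, by \eqref{one}.

The points $F'(\pm ne)$ are near a common flat of $Y$. By the above and (S3), a straight segment in that flat follows the row of $F'$ between them. In the limit, some line in a flat of $Y$ is at finite Hausdorff distance from the whole row. A height function is bounded along this line, so it has a lattice direction. Thus $\partial F'$ meets $L_0$.
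\end{proof}

\begin{proof}[Proof of Theorem~\ref{B}]
The `only if' part is Theorem~\ref{building} together with Proposition~\ref{all}. Every automorphism of a building of type $(2,3,6)$ preserves types, so the `if' part is \cite[Thm~1]{PS}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{A}]
By \cite{DSZ} and Theorem~\ref{B}, one of the three alternatives holds. In an asymptotic cone of a Euclidean building of dimension $\geq 2$, any two points lie in an isometrically embedded plane. So the groups in (3) are wide. Virtually cyclic groups are not wide, and neither are acylindrically hyperbolic groups \cite{Si}. The first two alternatives exclude each other by definition.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{C}]
Buildings of type $(3,3,3)$ are systolic, and type $(2,3,6)$ is covered by \cite{PS}. Conversely, a systolic group quasi-isometric to $Z$ is wide. So by Theorem~\ref{B}, $Z$ is quasi-isometric to a building of type $(2,3,6)$. Quasi-isometric Euclidean buildings have the same dimension, and their spherical buildings at infinity have isomorphic thick reductions \cite{KW}. Hence $Z$ has dimension $2$, and a generalized hexagon subdivides the thick generalized $n$--gon at infinity of $Z$. Thus $n$ divides $6$, which excludes type $(2,4,4)$.
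\end{proof}

\section{Appendix: buildings from trees at infinity}\label{sec:app}

Let $L$ now be any generalized hexagon, and put $\theta=\frac\pi6$. Suppose that each apartment $A$ is equipped with a copy $\E_A$ of $\E$, whose singular directions are labelled by the vertices of $A$. Suppose that for each $y\in A$ we have an affine function $x_y$ on $\E_A$, whose gradient is the Euclidean unit vector opposite to the direction $y$. We make two assumptions.

\begin{itemize}
\item[(a)] If $A$ and $B$ share a path of positive length, then some isomorphism of triangulated planes $\E_A\to\E_B$ matches the functions $x_y$ for all $y$ on this path.
\item[(b)] For each vertex $y$ there is a metric tree $T_y$ with ends labelled by the neighbours $z$ of $y$, and with Busemann functions $b_z$. For each $A\ni y$ there is a map $t_y$ from $\E_A$ onto the line of $T_y$ determined by $A$, such that $x_z=\cos\theta\,x_y+\sin\theta\,b_z\circ t_y$ for both neighbours $z$ of $y$ in $A$.
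\end{itemize}

If $y,y'$ are opposite, then by (a) the sum $x_y+x_{y'}$ has the same constant value $\kappa(y,y')$ on all the apartments containing both. For other pairs put $\kappa(y,y')=-\infty$.

\begin{thm}\label{recon}
For $p\in\E_A$, define a function $x^p$ on the vertex set of $L$ by
\[
x^p_y=\max_{z\in A}\big(\kappa(y,z)-x_z(p)\big).
\]
The set $Z$ of all the functions $x^p$ is a building of type $(2,3,6)$, possibly not locally finite, with apartments $\E_A$.
\end{thm}

Note that $x^p_y=x_y(p)$ for $y\in A$, so each $\E_A$ embeds in $Z$.

For a function $x$ and a path $zyz'$, let $\Delta_{zyz'}(x)$ be $x_z+x_{z'}-2\cos\theta\,x_y$ minus the constant value of this expression on the apartments containing the path. If $x_z$ and $x_{z'}$ are given by the formula in (b) for a point $t\in T_y$, then $\Delta_{zyz'}(x)$ is $2\sin\theta$ times the distance from $t$ to the line $zz'$. Along any path $y_0\ldots y_6$, summation by parts gives
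\begin{equation}\label{sturm}
x_{y_0}+x_{y_6}-\kappa(y_0,y_6)=\sum_{j=1}^5\frac{\sin j\theta}{\sin\theta}\,\Delta_{y_{j-1}y_jy_{j+1}}(x).
\end{equation}

For opposite $y,y'$, the perspectivity extends to an isometry $T_y=T_{y'}$. By (a) and (b), it matches $t_y$ with $t_{y'}$ on all the apartments containing both vertices. For $p\in\E_A$, $q\in\E_B$, $y\in A$ and $z\in B$, put
\[
D(y,z)=x_y(p)+x_z(q)-\kappa(y,z).
\]
We call the pair $(y,z)$ \emph{tight} if $D(y,z)=0$.

\begin{lemma}\label{propagate}
Suppose that $D\geq 0$ on $A\times B$, and that $(y,z)$ is tight. Then $t_y(p)=t_z(q)$. Neighbours $y'\in A$ of $y$ and $z'\in B$ of $z$ form a tight pair exactly when the corresponding ends lie in different directions from this point. In particular, each such $y'$ has a tight partner $z'$, and conversely.
\end{lemma}
\begin{proof}
If $y'$ and $z'$ label the same end, they are not opposite. Otherwise (b) gives
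\[
D(y',z')=\sin\theta\,\big(b_{y'}(t_y(p))+b_{z'}(t_z(q))-\min(b_{y'}+b_{z'})\big).
\]
If the two points were distinct, we could choose the ends $y',z'$ pointing away from each other, making this negative. The remaining assertions follow from the same formula.
\end{proof}

Let $H_0,H_1,H_2$ be three paths of length $6$ with common endpoints, which we call the \emph{poles}. They form three apartments, whose lines in the tree of a pole form a tripod. Using (a), glue the three planes along half-planes, which we also denote by $H_0,H_1,H_2$. The composition of the three identifications is a reflection in $W$, so the common boundary line is a wall. We call the passage from one of the three planes to another a \emph{move}.

\begin{lemma}\label{invariance}
Let $A=H_0\cup H_1$ and $A'=H_0\cup H_2$. For $p$ in the closed half-plane $H_0$, the function $x^p$ is the same whether computed in $A$ or in $A'$.
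\end{lemma}
\begin{proof}
Fix a vertex $v$. Say that $w\in A$ is a \emph{maximizer} in $A$ at $p$ if it attains the maximum defining $x^p_v$. We claim that if a vertex $w\in H_0$ is a maximizer in $A$ at $p\in H_0$, then it is a maximizer in $A'$.

The claim implies the lemma. Indeed, applied to all orderings of the three paths, it shows that the three maxima agree on the wall. Suppose that a vertex of $H_2$ beats all the vertices of $A$ at an interior point of $H_0$. It continues to do so as we move in its direction, until we reach the wall. This is impossible, and we argue symmetrically for $H_1$.

We now prove the claim. Let $B$ be the apartment containing $w$, both its neighbours in $A$, and $v$. Using (a), identify $\E_B$ and $\E_{A'}$ with $\E_A$. Every vertex $y$ of $A$, $A'$ or $B$ then has a direction $\phi y$ in this plane, and $\phi v=-\phi w$. For opposite $y\in A\cup A'$ and $z\in B$, the function $D(y,z)$, evaluated at $q=p$, is affine with gradient $-(\phi y+\phi z)$.

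The vertex $w$ remains a maximizer when $p$ moves in directions near $\phi w$. So by continuity, we can assume that $p$ is interior to $H_0$ and generic. Here generic means that the ray $p(r)=p+r\phi w$, $r\geq 0$, lies in none of the finitely many zero lines of the functions $D(y,z)$, and avoids their pairwise intersection points.

Let opposite vertices $y,z$ be at distances $i,j$ from $w$, so that $i+j\geq 6$. If $i+j>6$, then $D(y,z)$ increases strictly along the ray. If $i+j=6$, then it is constant. In that case it is nonnegative, by \eqref{sturm} for the path through $w$. So all the $D(y,z)$ are nonnegative for large $r$. If this holds for $r=0$, then the claim follows, since $D(w,v)=0$.

Otherwise, let $r_0>0$ be the smallest parameter for which it holds. At $p(r_0)$ there is a tight pair whose function $D$ is not constant. Let $s$ be the linear reflection in the direction of its zero line, which is a singular direction. By genericity, every tight pair at $p(r_0)$ satisfies $\phi z=-\phi y$ or $\phi z=-s\phi y$. Call a tight pair \emph{critical} if $\phi z=-s\phi y$ and these directions lie strictly on the \emph{far} side of the mirror of $s$, that is, the side not containing $\phi w$. The pair that we started with is critical.

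Let $(y,z)$ be critical, and let $(y',z')$ be a neighbouring tight pair as in Lemma~\ref{propagate}. If $\phi z'=-\phi y'$, then $\phi y'$ is adjacent to both $\phi y$ and $s\phi y$, so it lies on the mirror. Thus $\phi z'=-s\phi y'$ in any case. Hence if $A\times B$ contains one critical pair, then every vertex of $A$ or $B$ on the far side belongs to a critical pair in $A\times B$. The same holds for $A'$.

If $A\times B$ contains a critical pair, then it contains one of the form $(y,v)$. We get $D(y,v)<0=D(w,v)$ at $r=0$, which contradicts the choice of $w$. So only $A'\times B$ contains critical pairs, and no vertex of $H_0$ lies on the far side. Thus the vertices of $A'$ on the far side are exactly the interior vertices of $H_2$.

Let $a$ be a pole, and let $y_1,y_2$ be its neighbours in $H_1,H_2$. There is a critical pair $(y_2,z)$, and by Lemma~\ref{propagate} it neighbours a tight pair containing $a$. Since $p(r_0)$ is interior to $H_0$, the ends $y_1$ and $y_2$ lie in the same direction from $t_a(p(r_0))$. By Lemma~\ref{propagate}, the pair $(y_1,z)\in A\times B$ is tight as well, and hence critical. This is a contradiction.
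\end{proof}

\begin{proof}[Proof of Theorem~\ref{recon}]
Let $x=x^p$ with $p\in\E_A$. Suppose that an edge $c$ meets $A$ in a vertex. Then $c$ extends to a path of length $6$ ending at the opposite vertex of $A$. The planes of the two resulting apartments containing $c$ cover $\E_A$. So by Lemma~\ref{invariance} and induction, moves retaining $x$ lead to an apartment containing any given edge.

In particular, for each vertex $y$ there is a point $t_y(x)\in T_y$ such that the formula in (b) holds for all the neighbours of $y$. Hence $\Delta(x)\geq 0$ on all paths of length $2$.

Suppose that $\Delta(x)$ vanishes along a path $y_0\ldots y_7$ in an apartment $B$. We claim that moves retaining $x$ lead from $A$ to $B$. First move to an apartment containing $y_0y_1$. Suppose that the current apartment contains $y_0\ldots y_j$, but not $y_{j+1}$. The point $t_{y_j}(x)$ lies on the line $y_{j-1}y_{j+1}$. So a move with pole $y_j$ retains $x$ and leads to an apartment containing $y_0\ldots y_{j+1}$. This proves the claim.

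Since moves are simplicial and are performed along walls, the Coxeter complexes $\E_A$ intersect along subcomplexes. It remains to verify the two axioms of a building \cite[\S4.1]{AB}.

\emph{Two apartments sharing a triangle are isomorphic by a map fixing their intersection.} By \eqref{sturm} and the claim, $\E_A\cap\E_B$ is the set of $p\in\E_A$ with $x^p_y+x^p_{y'}\leq\kappa(y,y')$ for all opposite $y,y'\in B$. The functions $p\mapsto x^p_y$ are convex, so this set is convex. The inequalities are equalities there, so the functions $x^p_y$ with $y\in B$ are affine on it. Thus the transition map is affine. On the common triangle it agrees with an isomorphism $\E_A\to\E_B$, and so it agrees with this isomorphism everywhere.

\emph{Any two points $x,x'$ lie in a common apartment.} By the first paragraph, they lie in apartments sharing an edge. These apartments are related by moves retaining that edge, so they intersect in $Z$. Since the functions $p\mapsto x^p_y$ are $1$--Lipschitz, $x'_y-x_y$ is bounded in $y$. Consider only the vertices $y$ of one type. By (a), the numbers $x'_y-x_y$ lie in finitely many cosets of a discrete subgroup of $\R$. So $|x'_y-x_y|$ attains a maximum $r$, say with $x'_y-x_y=r$.

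Choose an apartment containing $x'$ and $y$, and let $y'$ be its vertex opposite to $y$. Then $x_y+x_{y'}\leq x'_y+x'_{y'}=\kappa(y,y')$. By \eqref{sturm}, both $\Delta(x)$ and $\Delta(x')$ vanish along all the paths of length $6$ from $y$ to $y'$. Choose a line in $T_y$ through $t_y(x)$ and $t_y(x')$. By the claim, the corresponding apartment through $y$ and $y'$ contains both $x$ and $x'$.
\end{proof}

\end{document}
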